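\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\II}{\mathrm{II}}
\newcommand{\spa}[1]{\langle #1\rangle}

\begin{document}

\title[General tensors in arbitrary characteristic]{On the rank and the decompositions of general tensors in arbitrary characteristic and over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{N-1}$ be a Segre variety of dimension $n$. For a set of formats of density one in each order $s\ge3$, we prove that, in every characteristic, the variety of decompositions of a general tensor into $k$ summands is non-empty and irreducible whenever $k(n+1)>N$. Consequently, if $n+1\nmid N$, all but a proportion $O(1/q)$ of the tensors over $\FF_q$ have rank exactly $\lceil N/(n+1)\rceil$. This applies to $a\times a\times a$ tensors for all large $a$. For the same formats no secant variety is defective, in any characteristic. Generic identifiability holds in every subgeneric rank if $s\ge4$, and in all but possibly the last two if $s=3$.
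\end{abstract}

\maketitle

\section{Introduction}

The first two questions about a tensor are how many decomposable summands it needs and in how many ways they can be chosen. For general tensors, a count of parameters suggests the answers.

Let $X\subset\PP^{N-1}$ be the Segre embedding of $\PP^{n_1}\times\dots\times\PP^{n_s}$. Put $n=\sum n_i$ and $m=n+1$, so that a sum of $k$ decomposable tensors depends on $km$ parameters. If $km<N$, one expects $X$ to be \emph{$k$-identifiable}: a general such sum should determine its summands. If $km>N$, one expects a general tensor to have a family of decompositions of dimension $km-N$. Over $\mathbb C$, the conjectural exceptions are listed in \cite{AOP} and \cite{COV}.

The generic rank is known for special families, among them cubical tensors of order three \cite{Li,St} and binary tensors \cite{CGG}. Identifiability has been approached through the contact loci of Chiantini and Ciliberto \cite{CC}. Ballico, Bernardi and Chiantini \cite{BBC} deduced $k$-identifiability from the non-defectivity of the $(k+n-1)$-th secant variety. Casarotti and Mella \cite{CM}, and then Massarenti and Mella \cite{MM}, replaced $k+n-1$ by $k+1$. Taveira Blomenhofer and Casarotti \cite{TC} proved non-defectivity outside an interval of about $2m$ values of $k$ around $N/m$.

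The theory of contact loci was developed in characteristic zero, and the theorem of \cite{MM} is false in characteristic $p$ (Example \ref{herm}). The last section of \cite{BBC} gives a substitute in positive characteristic, but it does not apply to Segre embeddings.

Over a finite field there is a further difficulty. Counting gives a lower bound for the rank of most tensors \cite{Ho}, but knowing the generic rank does not give the matching upper bound. For instance, the generic rank of $2\times2\times2$ tensors is $2$, while about half of those over a large field $\FF_q$ have rank $3$. Even a positive-dimensional variety of decompositions may have no rational point, because Frobenius may permute its components.

We address these problems for the following formats. Call a format \emph{large} if
\begin{enumerate}
\item[(a)] $N\ge40m^3$, which forces $s\ge4$; or
\item[(b)] it is $a\times b\times c$ with $C_0c^{3/4}\le a\le b\le c$.
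\end{enumerate}
Here $C_0$ is an absolute constant, fixed in Proposition \ref{three}. For each $s\ge3$, the proportion of large formats among those with sides at most $R$ tends to $1$ as $R\to\infty$.

\begin{theorem*}[see Theorem \ref{main}]
For a large format over an algebraically closed field of any characteristic $p\ge0$, the following hold.
\begin{enumerate}
\item[(i)] The affine tangent spaces at $k$ general points of $X$ span a space of dimension $\min\{km,N\}$.
\item[(ii)] If $km>N$, the decompositions of a general tensor into $k$ summands form an irreducible variety of dimension $km-N$.
\item[(iii)] In case {\rm(a)}, $X$ is $k$-identifiable whenever $km<N$. In case {\rm(b)}, it is $k$-identifiable if $(k+2)m\le N$, and also if $(k+1)m\le N$ and $p\ne2$.
\end{enumerate}
\end{theorem*}

Part (ii) gives the exact answer over large finite fields.

\begin{theorem*}[see Theorem \ref{finite}]
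Fix a large format with $m\nmid N$. As $q$ ranges over all prime powers, a proportion $1-O(1/q)$ of the tensors over $\FF_q$ have $\FF_q$-rank exactly $\lceil N/m\rceil$.
\end{theorem*}

Thus, for every large $a$ and $q\to\infty$, almost every bilinear map $\FF_q^a\times\FF_q^a\to\FF_q^a$ has bilinear complexity exactly $\lceil a^3/(3a-2)\rceil$. We do not treat the formats that are not large, and in case (b) the identifiability of the last subgeneric rank (the last two if $p=2$) is left open.

The proof lets the double points collide in threes. The limit of each triple consists of a fixed scheme and three further conditions, which can be varied while that scheme stays in place. This freedom turns approximate interpolation results into exact ones. It also shows that, when $km>N$, the sum map is smooth along a whole line, and the connectedness theorem \cite{FH} then gives irreducibility.

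Collisions of fat points were used for secant problems in \cite{Ga,GM,GO}. Our approximate results rest on the stationarity argument of \cite{Ad,TC} in case (a), and on a splitting in the spirit of \cite{St,Li,AOP} in case (b).

\section{General notation}

Let $\KK$ be algebraically closed of characteristic $p\ge0$. Let $V=V_1\otimes\dots\otimes V_s$, with $s\ge3$ and $\dim V_i=n_i+1\ge2$. The group $G=\prod GL(V_i)$ acts irreducibly on $V$. We write $\hat X\subset V$ for the cone over $X$, and $T_x\subset V$ for its $m$-dimensional tangent space at $x\neq0$. For a finite set $A$, put $T(A)=\sum_{x\in A}T_x$.

A \emph{decomposition} of $u\in V$ is a point of the fibre over $u$ of the sum map $\hat X^k\to V$. We say that $X$ is \emph{$k$-independent} if $\dim T(A)=km$ for a general set $A$ of $k$ points. The sum map is then generically \'etale onto its image. The dimension of a sum of subspaces is lower semicontinuous, so we may bound it from below by passing to limits in Grassmannians.

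Fix $x=x^1\otimes\dots\otimes x^s$ and complements $\tau_i$ of $\spa{x^i}$ in $V_i$. Put $\tau=\bigoplus\tau_i\cong T_x/\spa x$. The chart $e\mapsto\bigotimes(x^i+e_i)$ identifies $V^*$ with the polynomials on $\tau$ of degree at most one in each $\tau_i$. Let $\II(e)$ be the quadratic term of this chart and $\II(e,e')$ its polar form. They take values in a complement of $T_x$, and their components are respectively
\[
e_i\otimes e_j\qquad\text{and}\qquad e_i\otimes e'_j+e'_i\otimes e_j\qquad(i<j).
\]
For $h\in T_x^\perp$ put $Q_h=h\circ\II$, and let
\[
\operatorname{Sing}Q_h=\{e\in\tau: Q_h(e)=0,\ Q_h(e,\cdot)=0\}.
\]

\begin{lemma}\label{iso}
If $R\subset\tau$ is a subspace with $\II(R,R)=0$, then either $R\subset\tau_i$ for some $i$, or $p=2$ and $\dim R=1$.
\end{lemma}

\begin{proof}
If $R$ lies in no $\tau_i$, it contains a vector $e$ with, say, $e_1,e_2\ne0$. Then $\II(e,e)=0$ gives $p=2$. For $e'\in R$, the equations $e_1\otimes e'_j=e'_1\otimes e_j$ show that $e'\in\spa e$.
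\end{proof}

\begin{lemma}\label{small}
Let $Y\subset\PP(W)$ be a Segre variety of dimension at least two, let $L\subset W^*$ be a subspace, and let $y\in Y$ be general. The restriction of $L$ to a general $3$-dimensional subspace of $T_y$ containing $y$ has rank $\min\{3,\dim L\}$.
\end{lemma}

\begin{proof}
It suffices to show that $L\to T_y^*$ has at least this rank. Using the torus, we may assume that $L$ is spanned by monomials. Their exponent vectors have entries $0,1$, and up to three distinct such vectors are affinely independent over any field.
\end{proof}

\section{Contact loci and identifiability}

Assume that $X$ is $k$-independent. Let $u$ be a generic point of the image of the sum map, with coordinates in an algebraically closed extension of $\KK$, and let $T$ be the tangent space to that image at $u$. By transcendence degree, every decomposition $(x_1,\dots,x_k)$ of $u$ is a generic point of $\hat X^k$. Hence $T=\bigoplus T_{x_j}$.

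Let $\Gamma_j$ be an irreducible component through $x_j$ of the \emph{contact locus} $\{z\in\hat X\setminus\{0\}:T_z\subset T\}$, with its reduced structure. The next lemma replaces the linearity of the fibres of the Gauss map, which is not available in characteristic $p$.

\begin{lemma}\label{contact}
The cone $\Gamma_j$ is smooth at $x_j$, and the space $\Pi=\bigoplus_jT_{x_j}\Gamma_j$ depends only on $u$. Moreover $T_{x_j}\Gamma_j/\spa{x_j}\subset\operatorname{Sing}Q_h$ for all $h\in T^\perp$, where $Q_h$ is computed at $x_j$.
\end{lemma}

\begin{proof}
Let $\KK_1$ be the algebraic closure of the field of definition $\KK(T)$ of $T$. Take a generic point $z$ of $\prod\Gamma_j$ over $\KK_1$. It specializes to $x=(x_j)$, so it is generic in $\hat X^k$ over $\KK$. Since $\bigoplus T_{z_j}=T$, the isomorphism $\KK(z)\cong\KK(x)$ fixes $\KK(T)$. Thus $x$ and $z$ have the same transcendence degree over $\KK_1$, and $x$ is generic in $\prod\Gamma_j$.

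It follows that the locus of $u$ over $\KK_1$ is the closure of $\sum\Gamma_j$. The sum map is unramified at $x$, so $\Pi$ is the tangent space at $u$ to this locus, which depends only on $u$. Finally, $h$ and its differential along $\hat X$ vanish on $\Gamma_j$. This gives the last assertion.
\end{proof}

\begin{proposition}\label{crit}
Assume that $X$ is $k$-independent and $km<N$. Assume that, for some $i$, we have $k\ge\dim V_i$ and $T_{x_1}\Gamma_1/\spa{x_1}\subset\tau_i$. Then $X$ is $j$-identifiable for all $j\le k$.
\end{proposition}

\begin{proof}
It suffices to treat $j=k$. Let $Y\subset\PP(W)$ be the product of the factors other than the $i$-th, and write $x_j=y_j\otimes c_j$. Put $U=\spa{y_1,\dots,y_k}$. By genericity, the hypothesis holds at every point of every decomposition of $u$. So $U$ is the smallest subspace with $\Pi\subset U\otimes V_i$, and it depends only on $u$.

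The independence of the $T_{x_j}$ implies that the $y_j$ are independent and that $T_{y_j}\cap U=\spa{y_j}$. Let $\bar T_j$ be the image of $T_{y_j}$ in $W/U$, and let $(y_j^*)$ be the dual basis of $U^*$. The differential of the span map $Y^k\dashrightarrow\operatorname{Gr}(k,W)$ is injective, with image
\[
\textstyle\bigoplus_j y_j^*\otimes\bar T_j\subset U^*\otimes W/U .
\]
This is the tangent space at $U$ to the image of the span map. It is therefore the same for any other decomposition $u=\sum y'_j\otimes c'_j$.

Suppose that the $y'_j$ are not the $y_j$, up to order and scaling. Then some $y_l'^*$ involves two of the $y_j^*$, say $y_1^*$ and $y_2^*$. The inclusion $y_l'^*\otimes\bar T'_l\subset\bigoplus y_j^*\otimes\bar T_j$ gives $\bar T_1=\bar T'_l=\bar T_2$. Hence
\[
L=(T_{y_1}+\spa{y_3,\dots,y_k})^\perp
\]
has rank at most one on $T_{y_2}$. By Lemma \ref{small}, $\dim L\le1$, so $T_{y_1}+U=W$. By symmetry $\bar T_j=W/U$ for all $j$, and $T$ contains every $W\otimes c_j$. As $k\ge\dim V_i$, we get $T=V$, a contradiction.

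Thus $u$ determines the $y_j$. Since they are independent, it determines the summands.
\end{proof}

\begin{proposition}\label{plus}
Let $k\ge\max_i\dim V_i$. If $X$ is $(k+2)$-independent, or if $p\ne2$ and $X$ is $(k+1)$-independent, then $X$ is $j$-identifiable for all $j\le k$.
\end{proposition}

\begin{proof}
For a general set $A\ni x_1$, put $E(A)=\{e\in\tau:\II(e,\tau)\subset T(A)\}$, computed at $x_1$. Suppose that $X$ is $(\sharp A+1)$-independent. Fix $j\ne1$, let $A'=A\setminus\{x_j\}$, and take general points $z,z'$. As $\II$ is symmetric,
\[
\II\big(E(A'\cup\{z\}),E(A'\cup\{z'\})\big)\subset T(A'\cup\{z\})\cap T(A'\cup\{z'\})=T(A').
\]
Let $z,z'$ tend to $x_j$, and then intersect over all $j\neq1$. We obtain $\II(E(A),E(A))\subset T_{x_1}$, that is, $\II(E(A),E(A))=0$.

Take $\sharp A=k$. If $E(A)$ lies in some $\tau_i$, we conclude by Lemma \ref{contact} and Proposition \ref{crit}. Otherwise $p=2$, and Lemma \ref{iso} shows that $E(A)$ and $E(A\cup\{z\})$ are the same line $\spa e$. By symmetry, this line is unchanged when any point other than $x_1$ is removed from $A\cup\{z\}$. Intersecting again gives $\II(e,\tau)=0$, which is impossible for $e\ne0$.
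\end{proof}

The Segre structure cannot be replaced here by the hypothesis of \cite{MM} that the Gauss map is finite.

\begin{example}\label{herm}
Let $q\ge3$ be a power of $p>0$, let $n\ge2$, and embed $\PP^n$ by $v\mapsto v\otimes v^{(q)}$, where $v^{(q)}$ is the coordinatewise power. The tangent spaces are $\KK^{n+1}\otimes v^{(q)}$. So the Gauss map is injective, and $n+1$ general tangent spaces are independent. However, $v_1\otimes v_1^{(q)}+v_2\otimes v_2^{(q)}$ is unchanged when the unitary group $U_2(q)$ acts on $(v_1,v_2)$; see \cite{Ch} for these forms. This gives $q(q-1)/2$ different decompositions.
\end{example}

\section{Collisions and the variety of decompositions}

Work in the chart $\tau$ at $x$. Let $P\subset\tau$ be a plane through the origin, with ideal $I$, and let $\mathfrak m$ be the ideal of the origin. The ideals
\[
I^2+\mathfrak m^3\qquad\text{and}\qquad I^2+\mathfrak m^2I+\mathfrak m^4
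\]
define schemes $Z\subset Z^+$ of lengths $3n$ and $3n+4$. If $Z^+$ imposes independent conditions on $V^*$, we call the pair of linear spans $D\subset D^+\subset V$ a \emph{cluster}. In that case $(D^+/D)^*=S^3P^*$.

\begin{lemma}\label{coll}
For a cluster, every hyperplane of $D^+$ containing $D$ is a limit of sums of three tangent spaces to $\hat X$.
\end{lemma}

\begin{proof}
Take three non-collinear points of $P$, and contract their double points to the origin by homotheties. Filter the coordinate ring of these double points by powers of $I$. The two pieces are the ring of three double points of $P$, and $n-2$ copies of the ring of three simple points of $P$.

The simple points tend to a double point of $P$. The only polynomial on $P$ of degree at most three that is singular at the three points is, up to a scalar, the equation of their triangle. If $\varphi$ is its leading form, the three double points of $P$ therefore tend to the scheme with ideal $(\varphi)+\mathfrak m^4$.

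So the whole limit is the subscheme of $Z^+$ defined by $\varphi$. Every binary cubic with distinct roots occurs as $\varphi$, and the other hyperplanes are obtained by closure.
\end{proof}

The point of the lemma is that $D$ does not depend on $\varphi$.

Fix a line $\ell=\PP(y\otimes\spa{c,c'})\subset X$ in the direction of the last factor. Put $T_\ell=\sum_{x\in\ell}T_x$, which has dimension at most $2m$.

\begin{definition}
An integer $k$ with $|km-N|\le m$ is \emph{collapsible} if $k=1+k_0+3\nu$, with $k_0\ge0$ and $\nu>m$, in such a way that the following hold. For general tangent spaces $T_1,\dots,T_{k_0}$ and general $G$-translates $(D_i,D_i^+)$, $1\le i\le\nu$, of a cluster:
\begin{enumerate}
\item[(A)] the sum $T_\ell+\sum T_j+\sum D_i$ is direct;
\item[(B)] $\sum T_j+\sum D_i+\sum_{i\le\nu-m}D_i^+=V$.
\end{enumerate}
\end{definition}

These conditions leave room: the dimensions fall short of $N$ by about $3\nu$ in (A), and exceed it by about $\nu$ in (B). Nevertheless they imply exact statements, by a count in the spirit of Rado's theorem on independent transversals.

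\begin{proposition}\label{free}
Let $k$ be collapsible. For $x\in\ell$ put $M_x=(T_x+\sum T_j+\sum D_i)^\perp$.
\begin{enumerate}
\item If $km\le N$, then $X$ is $k$-independent.
\item If $km<N$, then every open condition satisfied by $Q_h$ at $x$, for general $h\in M_x$, is also satisfied for some $h\in T(A)^\perp$, where $A\ni x$ is a general set of $k$ points.
\item If $km>N$ and $x_2,\dots,x_k$ are general, then $T_x+T_{x_2}+\dots+T_{x_k}=V$ for every $x\in\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (A), $\dim M_x=N-km+3\nu$ for every $x\in\ell$. The common subspace $M=(T_\ell+\sum T_j+\sum D_i)^\perp$ has dimension at least $3\nu-2m>3(\nu-m)$.

For $J\subset\{1,\dots,\nu\}$, consider the restriction
\[
\textstyle\pi_J=(\pi_i)_{i\in J}:M_x\to\bigoplus_{i\in J}(D_i^+/D_i)^*.
\]
By (B) and symmetry, it is injective if $\sharp J\ge\nu-m$. The rank of $\pi_J|_M$ is submodular in $J$ and depends only on $\sharp J$, so it is a concave function of $\sharp J$. Therefore
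\[
\operatorname{rank}\pi_J\ \ge\ \frac{\sharp J}{\nu-m}\dim M\ >\ 3\,\sharp J\qquad(1\le\sharp J\le\nu-m).
\]

Let $\Phi=\prod\PP((D_i^+/D_i)^*)\cong(\PP^3)^\nu$, and consider
\[
\mathcal I_x=\{(h,\varphi)\in(M_x\setminus\{0\})\times\Phi:\ \pi_i(h)\in\varphi_i\text{ for all }i\}.
\]
Stratify it by $J=\{i:\pi_i(h)=0\}$, a set with fewer than $\nu-m$ elements. The stratum $J=\emptyset$ is isomorphic to a dense open subset of $M_x$. Every other stratum has dimension at most
\[
\dim M_x-\operatorname{rank}\pi_J+3\,\sharp J<\dim M_x.
\]
The fibre over $\varphi$, with $0$ added, is the annihilator of
\[
\textstyle S_{x,\varphi}=T_x+\sum T_j+\sum D_{i,\varphi},
\]
where $D_{i,\varphi}\subset D_i^+$ is the hyperplane defined by $\varphi_i$. By Lemma \ref{coll}, each $D_{i,\varphi}$ is a limit of sums of three tangent spaces.

If $km\le N$, the bound on $\dim\mathcal I_x$ gives $\dim S_{x,\varphi}=km$ for general $\varphi$. This proves (1), and shows that $S_{x,\varphi}^\perp$ is a limit of spaces $T(A)^\perp$ with $x\in A$. If $km<N$, the fibres over general $\varphi$ fill a set of dimension $\dim M_x$. This set contains a dense subset of the first stratum, which proves (2).

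If $km>N$, then $\dim\mathcal I_x\le3\nu-1$. Non-empty fibres have positive dimension, so the image of $\mathcal I_x$ in $\Phi$ has codimension at least two. As $x$ moves on $\ell$, these images miss a general $\varphi$. For this $\varphi$ we have $S_{x,\varphi}=V$ for all $x\in\ell$. Since $\ell$ is complete, this is an open condition on the subspaces involved, and (3) follows.
\end{proof}

\begin{theorem}\label{irr}
Suppose that the conclusion of Proposition \ref{free}(3) holds for $k$. Then the generic fibre of $\hat X^k\to V$ is geometrically irreducible.
\end{theorem}

\begin{proof}
Let $\mathcal J\subset\PP(V^{\oplus k})$ be the projectivization of $\hat X^k$. Let $\mathcal J^\circ$ be the open set where all $x_j\ne0$, $\sum x_j\ne0$ and $\sum T_{x_j}=V$. The sum map $\mathcal J^\circ\to\PP(V)$ is smooth.

Let $\psi:V'\to\PP(V)$ be the normalization of $\PP(V)$ in the algebraic closure of its function field inside $\KK(\mathcal J)$. It suffices to prove that $\deg\psi=1$.

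The sum map factors through $\mathcal J^\circ\to V'$, and $\psi$ is \'etale at every point of the image. Indeed, a smooth map has \'etale local sections through any given point. These give local sections of $\psi$, which are local isomorphisms because $V'$ is normal.

Write $x_j=y_j\otimes c_j$ with $c_j\in V_s$, fix general $y_1,\dots,y_k$, and consider the linear space
\[
\Lambda=\PP\big(\textstyle\bigoplus_j y_j\otimes V_s\big)\subset\mathcal J.
\]
We claim that $\Lambda\setminus\mathcal J^\circ$ has codimension at least two. This is clear for the loci $c_j=0$ and $\sum x_j=0$. A hypersurface in the locus $\sum T_{x_j}\ne V$ would have a multihomogeneous equation, of positive degree in some $c_j$. It would then meet every line traced by $x_j$ in the direction of $V_s$, with the other points fixed and general. This contradicts the hypothesis.

A general line of $\Lambda$ thus lies in $\mathcal J^\circ$ and maps isomorphically onto a line $L\subset\PP(V)$. Its image $L'\subset V'$ is a section over $L$ along which $\psi$ is \'etale. Hence $L'$ is open and closed in $\psi^{-1}(L)$.

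By \cite{FH}, in any characteristic, the preimage of an irreducible curve under a finite surjection from an irreducible variety onto a projective space is connected. So $\psi^{-1}(L)=L'$, and $\deg\psi=1$.
\end{proof}

\section{Applications to concrete formats}

We now verify (A) and (B) for large formats.

\subsection*{Four or more factors}

\begin{lemma}\label{exist}
If $s\ge4$ and $n\ge5$, a general plane $P\subset\tau$ defines a cluster.
\end{lemma}

\begin{proof}
The map $V^*\to\mathcal O_{Z^+}$ is graded, and it is onto in degrees $0$ and $1$. Four different factors supply four pairwise independent linear forms on $P$. Their triple products span $S^3P^*$, so the map is onto in degree $3$.

Failure in degree $2$ would give a symmetric bilinear form $\theta\neq0$ on $\tau^*$ for which $P^\perp$ is totally isotropic and the $\tau_i^*$ are mutually orthogonal. The image $R$ of $\theta:\tau^*\to\tau$ is a direct sum of subspaces of the $\tau_i$, and isotropy gives $\dim(P\cap R)\ge\frac12\dim R$.

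If $\dim R\le2$, then $P$ contains a non-zero vector with at most two non-zero components. If $\dim R\ge3$, then $P\subset R$ and $\dim R\le4$, so the dimensions of the projections of $P$ to the $\tau_i$ add up to at most $4$. Neither happens for general $P$.
\end{proof}

The next lemma is the stationarity argument of \cite{Ad,TC}. We include the proof, which is valid in any characteristic.

\begin{lemma}\label{stat}
Let $S,A\subset V$ be subspaces, and let $\Sigma_j=g_1S+\dots+g_jS$ with $g_i\in G$ general. If $A\cap\Sigma_j\ne0$, then $\Sigma_{j+\dim A-1}=V$. In particular, if $d=\dim S>0$, then $\Sigma_{\lfloor N/d\rfloor+d-1}=V$.
\end{lemma}

\begin{proof}
Suppose that $0\ne A\cap\Sigma_j=A\cap\Sigma_{j+1}$. By symmetry, this subspace $A_0$ is independent of each $g_i$. Replacing every $g_i$ by $g^{-1}g_i$ shows that $gA_0\subset\Sigma_j$ for general $g$. By irreducibility, $\Sigma_j=V$.

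So, once positive, $\dim(A\cap\Sigma_j)$ grows strictly as long as $\Sigma_j\ne V$. This gives the first assertion. For the second, take for $A$ the first translate that meets the sum of the preceding ones.
\end{proof}

\begin{proposition}\label{four}
Assume $N\ge40m^3$. Then every $k$ with $|km-N|\le m$ is collapsible, and $X$ is $k$-identifiable whenever $km<N$.
\end{proposition}

\begin{proof}
The hypothesis forces $s\ge4$ and $m\ge7$, so clusters exist. Let $|km-N|\le m$ and put $\nu=\lfloor(k-1)/3\rfloor$, so that $k_0\le2$. Since $N\ge4m(3m+1)^2$,
\[
\nu-m\ge\frac N{3m}-\frac43-m\ge\frac N{3m+1}+3m.
\]
Lemma \ref{stat}, with $S=D^+$, gives (B).

Now let $\Sigma_j=D_1+\dots+D_j$, using as many general translates as needed. We have $3n\nu\le N-N/m\le N-40m^2$, so $\Sigma_{\nu+12m}\ne V$. By Lemma \ref{stat}, the sum $T_\ell+D_1+\dots+D_{\nu+9m}$ is direct. We may take $T_j\subset D_{\nu+j}$, and (A) follows.

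For identifiability, take $k=\lceil N/m\rceil-1$ and fix $x\in\ell$.

\smallskip
\emph{Step 1. If $\II(e,e')$ or $\II(e)$ is annihilated by $M_x$, then it is zero.}

Let $\mathcal Z$ be the set of vectors $\II(e,e')+t$, or the set of vectors $\II(e)+t$, with $t\in T_x$. It is the image of a polynomial map of degree two in $z=3m$ variables. It suffices to show that $\Sigma_{\nu+2}$ contains no non-zero point of $\mathcal Z$.

Otherwise, let $j\le\nu+2$ be minimal such that $\Sigma_j$ contains one. The span of $\mathcal Z$ has dimension at most $m^2$, so Lemma \ref{stat} gives $N\le3n(j+m^2)$. Hence $j>2z$.

The spaces $D_1,\dots,D_{j+2z}$ are independent. By symmetry and minimality, for each set $J$ of $j$ indices there is a point $v_J\in\mathcal Z\cap\bigoplus_{i\in J}D_i$ with all $j$ components non-zero. Choose a general linear form $\lambda_i$ vanishing on the $D_l$ with $l\ne i$. The product $\prod_{i\in J}\lambda_i$ is non-zero at $v_J$ and vanishes at every other $v_{J'}$. These products pull back to independent polynomials of degree at most $2j$ in $z$ variables. Thus
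\[
\binom{j+2z}{2z}\le\binom{2j+z}{z}\le2^z\binom{j+z}{z}.
\]
But the left side equals $\binom{j+z}z\prod_{i=z+1}^{2z}(1+j/i)$, and each factor in the product exceeds $2$. This is a contradiction.

\smallskip
\emph{Step 2. For general $h\in M_x$, either $\operatorname{Sing}Q_h=0$, or for some $i$ the map $\beta_h:\tau_i\to(\bigoplus_{j\ne i}\tau_j)^*$ given by the polar form of $Q_h$ is onto.}

Recall that if $\beta$ has maximal rank in a linear space of maps, then every member of the space sends $\ker\beta$ into $\operatorname{im}\beta$. So the radical $R$ of the polar form of $Q_h$ satisfies $Q_{h'}(R,R)=0$ for all $h'\in M_x$. By Step 1, $\II(R,R)=0$. If $R=0$ we are done. Otherwise we use Lemma \ref{iso}.

Suppose that $0\ne e\in R\subset\tau_i$, and let $e'\in\bigoplus_{j\ne i}\tau_j$ annihilate $\operatorname{im}\beta_h$. The same remark, applied to the maps $\beta_{h'}$, gives $Q_{h'}(e,e')=0$ for all $h'$. By Step 1, $e'=0$. So $\beta_h$ is onto.

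In the remaining case $R=\spa{e(h)}$, where $e(h)$ depends rationally on $h$ and $\II(e(h))\ne0$. If $Q_h(e(h))$ vanished identically, differentiation would give $Q_{h'}(e(h))=0$ for all $h'$, because $e(h)$ lies in the radical. This contradicts Step 1. So $\operatorname{Sing}Q_h=0$.

\smallskip
Both alternatives in Step 2 are open conditions, and both imply $\operatorname{Sing}Q_h\subset\tau_i$ for some $i$. As $k\ge m$, we conclude by Proposition \ref{free}(1),(2), Lemma \ref{contact} and Proposition \ref{crit}.
\end{proof}

\subsection*{Three factors}

Here Lemma \ref{stat} loses too much, and we use an explicit degeneration. Let $a\le b\le c$ be the dimensions of $V_1,V_2,V_3$, so that $m=a+b+c-2$. Put $W=V_1\otimes V_2$ and choose a basis $(f_t)_{t\in\mathbb Z/c}$ of $V_3$. We call $W\otimes f_t$ the $t$-th \emph{slice}.

Take independent vectors $\alpha,\alpha',\alpha''\in V_1$ and $\beta,\beta',\beta''\in V_2$, and write
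\[
(\alpha+u\alpha'+v\alpha'')\otimes(\beta+u\beta'+v\beta'')=y+uy_1+vy_2+u^2y_{11}+uvy_{12}+v^2y_{22}.
\]
Put $S=\spa{y_{11},y_{12},y_{22}}$ and $T_y=\alpha\otimes V_2+V_1\otimes\beta$. Define
\begin{align*}
\bar D&=T_y\otimes\spa{f_t,f_{t+1},f_{t+2}}+\spa{y,y_1,y_2}\otimes V_3+S\otimes f_t,\\
\bar D^+&=\bar D+S\otimes f_{t+1}+\spa{y_{22}\otimes f_{t+2}}.
\end{align*}
These spaces have dimensions $3n$ and $3n+4$, and $\bar D$ contains a translate of $T_\ell$.

\begin{lemma}\label{bar}
The pair $(\bar D,\bar D^+)$ is a limit of translates of a cluster.
\end{lemma}

\begin{proof}
At $y\otimes f_t$, take the plane spanned by $(\alpha',\beta',f_{t+1})$ and $(\alpha'',\beta'',f_{t+2})$. The span of $Z$ contains $T_y\otimes f_t$, $\spa{y,y_1,y_2}\otimes V_3$ and $S\otimes f_t$. It also contains
\[
V_1\otimes(\beta'\otimes f_t+\beta\otimes f_{t+1}),\qquad V_1\otimes(\beta''\otimes f_t+\beta\otimes f_{t+2}),
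\]
and the two analogous spaces for $V_2$. The span of $Z^+$ contains in addition
\[
y_{11}\otimes f_{t+1},\quad y_{12}\otimes f_{t+1}+y_{11}\otimes f_{t+2},\quad y_{22}\otimes f_{t+1}+y_{12}\otimes f_{t+2},\quad y_{22}\otimes f_{t+2}.
\]
Rescale the basis so that $f_{t+1}$ dominates $f_{t+2}$, and $f_{t+2}$ dominates $f_t$. The limits of the two spans contain $\bar D$ and $\bar D^+$. Comparing dimensions with the lengths of $Z$ and $Z^+$ proves the lemma.
\end{proof}

\begin{proposition}\label{three}
There is an absolute constant $C_0$ such that, if $a\ge C_0c^{3/4}$, every $k$ with $|km-N|\le m$ is collapsible.
\end{proposition}

\begin{proof}
Put $\nu=\lceil C_1c^{3/2}\rceil$ and $k_0=k-1-3\nu$. We choose $C_1$ large, and then $C_0$ large in terms of $C_1$. The constants implied by $O(\cdot)$ depend on neither. Note that $c\ge C_0^4$.

An \emph{object} is a space of type $T_{y\otimes f_t}$ (an \emph{ordinary} object, with \emph{support} $\{t\}$), or of type $\bar D$ or $\bar D^+$ (with support $\{t,t+1,t+2\}$). Each object is built from its own general vectors of $V_1$ and $V_2$. It is a direct sum of subspaces of the slices. We consider two collections, and in each we call $\Delta$ the sum of the dimensions of the objects:
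\begin{itemize}
\item $k_0$ ordinary objects and $\nu+1$ of type $\bar D$, so that $\Delta\le N+3m-3\nu$;
\item $k_0$ ordinary objects, $m$ of type $\bar D$ and $\nu-m$ of type $\bar D^+$, so that $\Delta\ge N+\nu-6m$.
\end{itemize}
By Lemma \ref{bar}, it suffices to show that general translates of the objects are independent in the first case and span $V$ in the second.

\smallskip
\emph{Step 1. Placing the objects.} If a type has $h$ objects, let $\lfloor(t+1)h/c\rfloor-\lfloor th/c\rfloor$ of them start at $t$. The number starting in any cyclic interval then differs by less than one from its proportional share.

Let $G_t$ be the set of objects whose support contains $t$. Let $d_t$ be the sum of the dimensions of the components of all objects in slice $t$. Then
\[
\rho_t:=\sharp G_t=ab/m+O(1).
\]
The components of an object have constant dimension outside its support, and dimension $O(c)$ on it. So the sum of the numbers $d_t-\Delta/c$ over any interval is $O(c)$.

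\smallskip
\emph{Step 2. Moving the overlaps.} Write $\alpha_i\otimes\beta_i$ for the point $y$ of object $i$. For distinct $i,j\in G_t$, the vector $\alpha_i\otimes\beta_j\otimes f_t$ belongs to both objects.

Choose a set $J_t\subset G_t$ of ordinary objects, and let $\omega_t=\sharp J_t(\sharp J_t-1)$. Let $\sigma$ be the shift $f_t\mapsto f_{t+1}$. Act on object $i$ by
\[
g_i=1+\varepsilon\lambda_i\sigma^3+\varepsilon^2\lambda'_i\sigma^4\in GL(V_3).
\]
Here the $\lambda'_i$ are distinct, and two distinct objects have the same $\lambda_i$ exactly when they lie in the same $J_t$.

As $\varepsilon\to0$, the limit of the sum of the translated objects contains all the original objects. It also contains the leading term of $(g_i-g_j)(\alpha_i\otimes\beta_j\otimes f_t)$. This is $\alpha_i\otimes\beta_j\otimes f_{t+4}$ if $i,j\in J_t$, and $\alpha_i\otimes\beta_j\otimes f_{t+3}$ otherwise.

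So the limit contains a subspace of slice $t$ with expected dimension
\[
L_t=L_t^0-\omega_{t-3}+\omega_{t-4},\qquad L_t^0=d_t-\rho_t(\rho_t-1)+\rho_{t-3}(\rho_{t-3}-1).
\]
We have $\sum L_t=\sum L_t^0=\Delta$. By Step 1 and telescoping, the sums of $L_t^0-\Delta/c$ over intervals are $O(c)$. Hence $L_t^0-\Delta/c=\eta_t-\eta_{t-1}$, with $0\le\eta_t=O(c)$.

Choose $\sharp J_{t-3}=O(\sqrt c)$ so that $\omega_{t-3}=\eta_t+O(\sqrt c)$. There are enough ordinary objects, since $ab/m\ge C_0^2\sqrt c/3$. Then
\begin{equation}\label{load}
L_t=\Delta/c+O(\sqrt c).
\end{equation}

\smallskip
\emph{Step 3. The subspace of slice $t$ has dimension $\min\{L_t,ab\}$.} Call the objects of $G_t$, $G_{t-3}$ and $J_{t-4}$ \emph{near}. These three sets are disjoint. Together they involve at most $2ab/m+O(C_1\sqrt c)$ vectors of $V_1$, and as many of $V_2$. Since
\[
a-\frac{2ab}m\ge\frac{a(a-2)}{3c}\ge\frac{C_0^2\sqrt c}{4},
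\]
these vectors are part of bases of $V_1$ and $V_2$.

In these bases, the spaces $T_y$ of the objects of $G_t$ fill $\rho_t$ rows and $\rho_t$ columns of an $a\times b$ matrix, with exactly $\rho_t(\rho_t-1)$ overlaps. The other vectors coming from near objects are the relevant $y_{11},y_{12},y_{22}$ for $G_t$, the relevant $y,y_1,y_2$ for the other two sets, and the moved vectors $\alpha_i\otimes\beta_j$. They occupy pairwise disjoint sets of entries outside those rows and columns. So the near objects contribute the expected dimension.

Every other object contributes a general space $\spa y$ or $\spa{y,y_1,y_2}$, whose parameters occur nowhere else in this slice. By Lemma \ref{small}, each adds the expected dimension until $W$ is filled.

\smallskip
Thus general translates of the objects span a space of dimension at least $\sum_t\min\{L_t,ab\}$. For $C_1$ large, \eqref{load} gives $L_t\le ab$ for all $t$ in the first collection, and $L_t\ge ab$ for all $t$ in the second.
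\end{proof}

\begin{theorem}\label{main}
For a large format, in any characteristic:
\begin{enumerate}
\item[(i)] $\dim T(A)=\min\{km,N\}$ for a general set $A$ of $k$ points;
\item[(ii)] if $km>N$, the generic fibre of $\hat X^k\to V$ is geometrically irreducible of dimension $km-N$;
\item[(iii)] in case {\rm(a)}, $X$ is $k$-identifiable if $km<N$; in case {\rm(b)}, it is $k$-identifiable if $(k+2)m\le N$, or if $(k+1)m\le N$ and $p\ne2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{four} and \ref{three}, the integers $\lfloor N/m\rfloor$ and $\lfloor N/m\rfloor+1$ are collapsible. Proposition \ref{free} gives (i) for these two values, and hence for all $k$. The conclusion of Proposition \ref{free}(3) persists when points are added, so Theorem \ref{irr} gives (ii).

In case (a), part (iii) is contained in Proposition \ref{four}. In case (b), apply Proposition \ref{plus} to the largest $k$ allowed in (iii), which exceeds $c$.
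\end{proof}

\section{Finite fields}

In this section the rank of a tensor over $\FF_q$ is computed with summands defined over $\FF_q$. All implied constants depend only on the format, and in particular not on the characteristic.

\begin{theorem}\label{finite}
Fix a large format, and let $q$ range over all prime powers.
\begin{enumerate}
\item If $km>N$, then all but $O(q^{N-1})$ tensors over $\FF_q$ have $q^{km-N}(1+O(q^{-1/2}))$ ordered decompositions into $k$ summands over $\FF_q$.
\item If $m\nmid N$, then all but $O(q^{N-1})$ tensors have rank exactly $\lceil N/m\rceil$. If $m\mid N$, all but $O(q^{N-1})$ have rank $N/m$ or $N/m+1$.
\item For $k$ as in Theorem \ref{main}{\rm(iii)}, a proportion $1-O(1/q)$ of the $k$-tuples of decomposable tensors over $\FF_q$ are determined, up to order, by their sum.
\end{enumerate}
\end{theorem}

\begin{proof}
The sum map $\hat X^k\to V$ is defined over $\mathbb Z$. The $\FF_q$-points of $\hat X$ are the tensors of rank at most one over $\FF_q$.

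Let $km>N$. Let $\mathcal B\subset\mathbb A^N_{\mathbb Z}$ be the set of points whose fibre is not geometrically irreducible of dimension $km-N$. It is constructible \cite[\S9]{EGA}. By Theorem \ref{main}(ii), it contains the generic point of neither $\mathbb A^N_{\mathbb Q}$ nor any $\mathbb A^N_{\FF_p}$.

So a non-zero integer polynomial vanishes on $\mathcal B$. For each of the finitely many primes $p$ that divide all its coefficients, some other non-zero polynomial over $\FF_p$ vanishes on $\mathcal B\cap\mathbb A^N_{\FF_p}$. Hence $\sharp\mathcal B(\FF_q)=O(q^{N-1})$. The fibres over the other rational points are geometrically irreducible and are defined by equations of bounded number and degree. The Lang--Weil estimate \cite{LW} gives (1).

For (2), apply (1) with $k=\lfloor N/m\rfloor+1$, and note that only $O(q^{jm})$ tensors have rank at most $j$.

For (3), the tuples whose sum has a second decomposition over the algebraic closure form a constructible subset of $\hat X^k$ over $\mathbb Z$. By Theorem \ref{main}(iii), it misses the generic point in each characteristic concerned. The same argument bounds its number of rational points by $O(q^{km-1})$.
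\end{proof}

\begin{example}
The format $a\times a\times a$ is large for $a\ge C_0^4$. Here $m=3a-2$, and $m\mid a^3$ would force $m\mid8$. So for every such $a>2$, a proportion $1-O(1/q)$ of the $a\times a\times a$ tensors over $\FF_q$ have rank exactly $\lceil a^3/(3a-2)\rceil$. This holds in particular along the fields $\FF_{2^e}$.
\end{example}

\end{document}
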